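\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assums}[theo]{Assumptions}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\me}{\mathsf e}
\newcommand{\mv}{\mathsf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\Re}{\operatorname{Re}}

\title[A Kreiss matrix theorem for boundary value problems]{Hyperbolic systems on networks in any dimension:\\ Well-posedness and a Kreiss matrix theorem for boundary value problems}
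\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Kreiss matrix theorem to boundary value problems. A constant coefficient system of any order on a half-space, with any translation invariant boundary condition, generates a strongly continuous semigroup on $L^2$ if and only if $\|(\lambda-\cA)^{-1}\|\le K/(\Re\lambda-\omega)$ in a right half-plane. As a consequence we determine all well-posed vertex conditions for symmetrizable hyperbolic systems with constant principal part on the product of a network with $\R^{d-1}$, the junctions being noncharacteristic. The answer is one matrix inequality per vertex. It contains both the dissipative conditions of Lax and Phillips and the uniform Kreiss--Lopatinskii condition. The same method shows that the resolvent condition characterizes the stability of difference schemes on a half-space.
\end{abstract}

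\maketitle

\section{Introduction}

The subject of this paper is the question which boundary or transmission conditions make a linear evolution equation well-posed in $L^2$. Our guiding example is the hyperbolic system
\begin{equation}\label{eq:net}
\dot u_\me=M_\me\partial_xu_\me+\sum_{j=1}^{d-1}M_{\me,j}\partial_{y_j}u_\me+N_\me u_\me,\qquad x\in(0,\ell_\me),\ y\in\R^{d-1},
\end{equation}
where $\me$ runs over the edges of a network and the boundary values at each vertex $\mv$ must lie in a given subspace $Y_\mv$. For $d\ge2$ each edge is a layer, and the layers are glued along their faces.

For $d=1$, Kramar Fijav\v z, Mugnolo and Nicaise \cite{KMN} obtain a semigroup when $Y_\mv$ has the right dimension and the energy flux is nonpositive on it. This approach goes back to Lax and Phillips \cite{LP} and works in every dimension, see also \cite{Rau85}, but it only gives a sufficient condition. For smoothly diagonalizable systems with $d=1$ the exact condition is known: the outgoing waves must be free and must determine the incoming ones \cite{Eng,JMZ}. For $d\ge2$ this is far from enough.

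A second sufficient condition is the uniform Kreiss--Lopatinskii condition \cite{Kre70}. It yields a resolvent estimate that also controls the boundary values. Rauch \cite{Rau72}, Audiard \cite{Aud} and M\'etivier \cite{Met} used this control to prove semigroup estimates for increasingly general systems. However, the uniform condition fails for many well-posed problems, for instance whenever there are surface waves. We refer to \cite{BS} for an account of both theories.

If there is no boundary and the coefficients are constant, the Kreiss matrix theorem \cite{Kre59,Kre62} gives a complete answer. The spatial operator $\cA$ generates a semigroup if and only if, for some $K$ and $\omega$,
\begin{equation}\label{eq:kreiss}
\|(\lambda-\cA)^{-1}\|\le\frac{K}{\Re\lambda-\omega}\qquad\text{for all }\Re\lambda>\omega .
\end{equation}
For hyperbolic problems on a half-space, estimates of this type were studied by Agemi and Shirota \cite{AS}, Sakamoto \cite{Sak} and Rauch \cite{Rau72b}. They express well-posedness for zero initial data in norms that are integrated in time. For scalar equations of second order, Miyatake \cite{Miy} characterized well-posedness with initial data as well. In general the passage from \eqref{eq:kreiss} to a semigroup meets the obstacle that a tangential Fourier transform leaves operators on $L^2(0,\infty)$, not matrices. In infinite dimension the Kreiss matrix theorem is false \cite{EZ}, and related resolvent tests fail even for rank-one perturbations of unitary operators \cite{NT}.

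We show that \eqref{eq:kreiss} is nevertheless sufficient, for every constant coefficient system on a half-space and every translation invariant boundary condition (Theorem~\ref{thm:half}). The system may have any order and need not be symmetrizable, its characteristics may change multiplicity, and the boundary may be characteristic. To our knowledge this is new even for symmetric hyperbolic systems with noncharacteristic boundary. It leads to an explicit parametrization of all spaces $Y_\mv$ for which \eqref{eq:net} is well-posed (Theorem~\ref{thm:net}).

Both results come from a theorem on finite-rank perturbations of Wiener--Hopf operators with rational data (Theorem~\ref{thm:main}). As in the proofs of the matrix theorem in \cite{LT,Spi}, what matters is that the degree of the data is bounded. A new difficulty is that a boundary signal decaying like $t^{-1/2}$ is compatible with the size of the resolvent, although it emits an infinite amount of energy. We rule out such signals by combining the resolvent identity with the fact that a semialgebraic function cannot grow logarithmically.

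The paper is organized as follows. Section~\ref{sec:setting} introduces the operators we deal with. Section~\ref{sec:power} contains the core of the proof, and Section~\ref{sec:wp} the two well-posedness theorems. In Section~\ref{sec:ex} we discuss Dirac systems, including well-posed junctions covered by neither classical theory, and difference schemes. The tools from real algebraic geometry are collected in an appendix.

\section{General setting and main examples}\label{sec:setting}

Let $d,k,m\ge1$ and $\R^d_+=(0,\infty)\times\R^{d-1}$. Let $P=P(\partial_x,\partial_y)$ be a $k\times k$ matrix of differential operators of order at most $m$ with constant complex coefficients.

\begin{assums}\label{ass:half}
$\cA$ is a closed operator on $L^2(\R^d_+)^k$ with the following properties.
\begin{enumerate}[(1)]
\item $C_c^\infty(\R^d_+)^k\subset D(\cA)$, and $\cA u=Pu$ in the sense of distributions for all $u\in D(\cA)$.
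\item $D(\cA)$ is invariant under all translations in $y$.
\end{enumerate}
\end{assums}

\begin{exa}
Let $P=M\partial_x+\sum_jM_j\partial_{y_j}+N$. If $u$ and $Pu$ are square integrable, then $Mu$ has a trace in $H^{-1}(\R^{d-1})^k$. Any homogeneous linear condition with constant coefficients on this trace defines an operator satisfying Assumptions~\ref{ass:half}.
\end{exa}

\begin{exa}
A star of semi-infinite edges corresponds to a block diagonal $P$, with one block for each edge. The blocks may have different orders. Thus strings, beams, and transport, heat, Schr\"odinger or Airy equations may be coupled in any way at the centre. Hybrid systems of this kind appear in \cite{HM} and \cite[Section~5]{KMN}.
\end{exa}

We write $L^2$ for the space of $\C^k$-valued functions on $i\R$ with $\|u\|^2=\frac1{2\pi}\int|u(i\xi)|^2\,d\xi<\infty$. The Laplace transform identifies $L^2(0,\infty)^k$ with the Hardy space $H^2\subset L^2$ of the half-plane $\C_+=\{\Re\zeta>0\}$. Let $\Pi_+$ be the orthogonal projection onto $H^2$, and $\Pi_-=I-\Pi_+$.

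A vector or matrix valued function is \emph{rational of order $\le n$} if it equals $p/q$, where $p$ and $q$ are polynomials of degree at most $n$, and $q$ is scalar and has no zeros on $i\R$.

\begin{defi}
An operator $T$ on $H^2$ is \emph{rational of order $\le n$} if $k\le n$ and
\[
Tu=\Pi_+(\Phi u)+\sum_{i=1}^n\langle u,a_i\rangle b_i,
\]
where the matrix function $\Phi$ is bounded on $i\R$, $a_i,b_i\in H^2$, and $\Phi,a_i,b_i$ are rational of order $\le n$.
\end{defi}

In this case $T^*$ is rational of order $\le n$, too. Nothing is assumed about the size of the coefficients or the distance of the poles from $i\R$.

\section{Power boundedness: the case of rational operators}\label{sec:power}

Throughout this section $T$ is rational of order $\le n$, its spectrum lies in the closed unit disc, and
\begin{equation}\label{eq:kreissT}
\|(z-T)^{-1}\|\le\frac K{|z|-1}\qquad\text{for all }|z|>1 .
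\end{equation}
The letter $C$ denotes constants that depend only on $n$ and $K$. An order, a complexity (see Appendix~\ref{app}) or a cardinality is called \emph{bounded} if it is at most such a constant. In integrals with respect to $\theta$ we always put
\[
z=(1+\gamma)e^{i\theta},\qquad 0<\gamma\le1 .
\]
By $\Delta(w,t)$ we denote the open disc with centre $w$ and radius $t$, and by $\avg_\Delta$ the mean value with respect to area.

Our aim is the estimate
\begin{equation}\label{eq:goal}
\gamma\int_0^{2\pi}\|(z-T)^{-1}f\|^2\,d\theta\le C\|f\|^2 .
\end{equation}
We prove it first for rational $f$ and then for all $f\in H^2$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(1)]
\item We have $Tu=\Phi u+Gu$, where $G=\sum_i\langle\cdot,a_i\rangle b_i$ is a sum of at most $n+n^2$ terms and $a_i\in H^2$, $b_i\in L^2$ are rational of order $\le n$.
\item For $|z|>1$ and $\zeta\in i\R$ the matrix $z-\Phi(\zeta)$ has an inverse of norm at most $K/(|z|-1)$, and
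\begin{equation}\label{eq:free}
\gamma\int_0^{2\pi}|(z-\Phi(\zeta))^{-1}w|^2\,d\theta\le C|w|^2,\qquad w\in\C^k .
\end{equation}
\item If $f\in H^2$ is rational of order $\le n$, then $u(z)=(z-T)^{-1}f$ is rational of bounded order. Its coefficients depend semialgebraically on $z$, and $\langle u(z),a_i\rangle$ and $\langle u(z),u(z')\rangle$ are semialgebraic functions, all with bounded complexity.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\Pi_-(\Phi u)$ is the sum of the principal parts of $\Phi u$ at the poles of $\Phi$ in $\C_+$. It depends on $u$ through at most $kn$ values of components of $u$ and of their derivatives. These values are inner products of $u$ with rational functions of order $\le n$.

(2) For $u\in L^2$ let $u_t=e^{-t\zeta}u$. As $t\to\infty$, we have $u_t\to0$ weakly and $\Pi_-u_t\to0$ in norm. Since $G$ has finite rank, $(z-T)\Pi_+u_t-(z-\Phi)u_t\to0$ in norm. Hence $(|z|-1)\|u\|\le K\|(z-\Phi)u\|$ for all $u\in L^2$, so each matrix $\Phi(\zeta)$ satisfies \eqref{eq:kreissT}. The Kreiss matrix theorem, in the form of \cite{Spi}, gives $\|\Phi(\zeta)^j\|\le ekK$ for all $j\ge0$. Now \eqref{eq:free} follows from Parseval's identity.

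(3) The first claim follows from
\begin{equation}\label{eq:split}
u(z)=(z-\Phi)^{-1}\big(f+Gu(z)\big).
\end{equation}
For a rational $g\in L^2$, the splitting $g=\Pi_+g+\Pi_-g$ is its unique decomposition into strictly proper rational functions with poles in the left and in the right half-plane, respectively. This is a first-order condition on the coefficients. If $u,v\in L^2$ are rational and $g$ is the rational function equal to $u\cdot\bar v$ on $i\R$, then $\langle u,v\rangle=\lim_{\zeta\to\infty}\zeta\,(\Pi_+g)(\zeta)$ by the residue theorem. So $\Pi_+$, the inner product, and hence $T$ act semialgebraically on rational functions of a given order. The relation $u(z)=p/q$ is therefore defined by the first-order formula ``$p/q\in H^2$ and $(z-T)(p/q)=f$'', and (S1) in Appendix~\ref{app} applies.
\end{proof}

\subsection{Abel means}

The next lemma excludes the borderline behaviour mentioned in the introduction. The use of dyadic averages in its proof is borrowed from the work of James on super-reflexive spaces \cite{Jam}.

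\begin{lemma}\label{lem:abel}
Let $A$ be a bounded operator on a Hilbert space such that $R(r)=(r-A)^{-1}$ exists and $\|rR(r)\|\le K$ for all $r>0$. Given a vector $f$, put
\[
x(r)=rR(r)f,\qquad W_r=rAR(r)^2 .
\]
If $(r,s)\mapsto\|x(r)-x(s)\|$ is semialgebraic of bounded complexity, then
\[
\sum_{j\in\Z}\|W_{2^j}f\|\le C\|f\| .
\]
\end{lemma}

\begin{proof}
We have $\|W_r\|\le K(K+1)$ and $rx'(r)=-W_rf$. In particular $\varphi(r)=\|W_rf\|$ is semialgebraic of bounded complexity. The resolvent identity gives $x(s)-x(r)=(r-s)AR(r)R(s)f$, and then
\begin{equation}\label{eq:Wx}
W_sx(r)=\frac r{r-s}\,W_sf-\frac{rs}{(r-s)^2}\,\big(x(s)-x(r)\big),\qquad r\ne s .
\end{equation}

Suppose that $0<\delta\le\varphi\le2\delta$ on an interval $[a,b]$. We claim that $b/a$ is bounded. By Lemma~\ref{lem:nolog} there is a bounded $C_0$ such that
\[
\|x(r)-x(s)\|\le C_0\delta\qquad\text{for all }r,s\in[a,b].
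\]
By \eqref{eq:Wx} we can therefore fix a bounded $\Lambda>1$ such that, for $r,s\in[a,b]$,
\begin{equation}\label{eq:sep}
\|W_sx(r)-W_sf\|\le\frac\delta4\quad\text{if }r\ge\Lambda s,\qquad\quad
\|W_sx(r)\|\le\frac\delta4\quad\text{if }r\le\frac s\Lambda .
\end{equation}
Let $\nu\ge1$ be an integer with $a\Lambda^{2^{\nu+1}}\le b$, and put $y_j=x(a\Lambda^{2j})-x(a)$ for $0\le j<2^\nu$. Let $y'$ be a convex combination of the $y_i$ with $i\le j$, and $y''$ one of the $y_i$ with $i>j$. Taking $s=a\Lambda^{2j+1}$ in \eqref{eq:sep} we get $\|W_s(y''-y')\|\ge\delta/2$. Hence
\[
\|y''-y'\|\ge\varepsilon\delta,\qquad\varepsilon=\frac1{2K(K+1)},
\]
and by the parallelogram law
\[
\Big\|\frac{y'+y''}2\Big\|^2\le\frac{\|y'\|^2+\|y''\|^2}2-\frac{\varepsilon^2\delta^2}4 .
\]By induction on $l$, the mean of the $y_j$ over a dyadic block of $2^l$ indices has squared norm at most $(C_0^2-l\varepsilon^2/4)\delta^2$. Thus $\nu\le4C_0^2/\varepsilon^2$, which proves the claim.

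Let $L$ be a bounded power of $2$ that exceeds all such ratios $b/a$. If $\varphi$ is monotone on $[r,Lr]$, then the smaller of $\varphi(r)$ and $\varphi(Lr)$ is at most half the larger. By (S2), $(0,\infty)$ splits into a bounded number of intervals on which $\varphi$ is monotone. On each of them the sum of the $\varphi(2^j)$ is at most $2\log_2L\cdot\sup\varphi\le C\|f\|$.
\end{proof}

\subsection{Orbits of rational vectors}

\begin{prop}\label{prop:rat}
Estimate \eqref{eq:goal} holds for every $f\in H^2$ that is rational of order $\le n$.
\end{prop}

\begin{proof}
Let $u(z)=(z-T)^{-1}f$ and $\beta_i(z)=\langle u(z),a_i\rangle$, so that $Gu(z)=\sum_i\beta_i(z)b_i$. By Lemma~\ref{lem:basic}(3) we may apply Lemma~\ref{lem:doubling} to the functions $1$, $z$, $\beta_i(z)$, $z\beta_i(z)$. It yields a set $\Sigma_0\subset\C$ of bounded cardinality. Let $\Sigma$ consist of $1$ and the points $s/|s|$ with $0\ne s\in\Sigma_0$, and let $\rho(\theta)$ be the distance from $e^{i\theta}$ to $\Sigma$. The distance from $e^{i\theta}$ to $\Sigma_0$ is at least $\rho(\theta)/2$.

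The set $\{\rho\le200\gamma\}$ has measure at most $C\gamma$. By \eqref{eq:kreissT}, it contributes at most $C\|f\|^2$ to \eqref{eq:goal}. Its complement is covered by the sets
\[
J_{\sigma,r}=\{\theta:\ r<\rho(\theta)=|e^{i\theta}-\sigma|\le2r\},
\]
where $\sigma\in\Sigma$ and $r$ is a power of $2$ with $100\gamma\le r\le1$. Each $J_{\sigma,r}$ is covered by a bounded number of arcs
\[
I=\{\theta:\ |e^{i\theta}-e^{i\theta_0}|\le r/100\},\qquad\theta_0\in J_{\sigma,r}.
\]
Fix such an arc and put
\[
z_r=(1+r)\sigma,\qquad f_r=(T-\sigma)u(z_r),\qquad\varphi_\sigma(r)=r\|(z_r-T)^{-1}f_r\| .
\]
We are going to show that
\begin{equation}\label{eq:onescale}
\gamma\int_I\|u(z)\|^2\,d\theta\le C\Big(\frac\gamma r\|f\|^2+\varphi_\sigma(r)^2\Big).
\end{equation}
This suffices. Indeed, Lemma~\ref{lem:abel} applies to $A=\bar\sigma T-I$, and for this operator $\|W_rf\|=\varphi_\sigma(r)$. So the right-hand side of \eqref{eq:onescale}, summed over $\sigma$ and $r$, is at most $C\|f\|^2$.

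To prove \eqref{eq:onescale}, define for $|z'|>1$
\begin{align}
y(z')&=(z'-\sigma)u(z')-(z_r-\sigma)u(z_r)=(z_r-z')(z'-T)^{-1}f_r,\label{eq:y}\\
v(z')&=(z'-\Phi)y(z')=(z_r-z')f_r+Gy(z').\notag
\end{align}
For fixed $\zeta\in i\R$, each component of $z'\mapsto v(z')(\zeta)$ is a linear combination of $1$, $z'$, $\beta_i(z')$ and $z'\beta_i(z')$. Let $z_0=(1+r/100)e^{i\theta_0}$ and $\Delta'=\Delta(z_0,r/200)$. The disc $\Delta(z_0,r/4)$ does not meet $\Sigma_0$, we have $|z'|\ge1+r/200$ on $\Delta'$, and $|z-z_0|\le r/8$ for $\theta\in I$. For fixed $\theta\in I$ and $\zeta$, apply Lemma~\ref{lem:doubling} to the components of $z'\mapsto(z-\Phi(\zeta))^{-1}v(z')(\zeta)$. Suppressing $\zeta$, we obtain
\[
|y(z)|^2\le C\avg_{z'\in\Delta'}\big|(z-\Phi)^{-1}v(z')\big|^2
=C\avg_{z'\in\Delta'}\big|y(z')+(z'-z)(z-\Phi)^{-1}y(z')\big|^2 .
\]
Integrate over $\theta\in I$, using \eqref{eq:free} and $\gamma\le r$, and then over $\zeta$. This gives
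\[
\gamma\int_I\|y(z)\|^2\,d\theta\le Cr^2\sup_{z'\in\Delta'}\|y(z')\|^2 .
\]
For $z'\in\Delta'$ we have $|z_r-z'|\le4r$, and so $\|(z'-T)^{-1}(z_r-T)\|\le C$ by \eqref{eq:kreissT}. Hence $\|y(z')\|\le C\varphi_\sigma(r)$ by \eqref{eq:y}. Finally, $|z-\sigma|\ge r/2$ on $I$ and $\|(z_r-\sigma)u(z_r)\|\le K\|f\|$. Therefore
\[
\|u(z)\|\le\frac2r\big(K\|f\|+\|y(z)\|\big),\qquad\theta\in I,
\]
and \eqref{eq:onescale} follows.
\end{proof}

\subsection{From rational to arbitrary vectors}

For $w\in\C_+$ and $t>0$ let $B(w,t)=\Delta(w,t\Re w)$. Let $\kappa_w(\zeta)=\sqrt{2\Re w}/(\zeta+\bar w)$ be the normalized reproducing kernel, and $e_1,\dots,e_k$ the canonical basis of $\C^k$.

\begin{lemma}\label{lem:carleson}
Let $Z\subset\C_+$ be a semialgebraic set of dimension at most $1$ and bounded complexity. For each $f\in H^2$ there are discs $B_j\subset\C_+$ and numbers $c_j\ge0$ with $\sum_jc_j\le C\|f\|^2$ such that
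\begin{equation}\label{eq:rkt}
|\langle f,h\rangle|^2\le\sum_jc_j\avg_{w\in B_j}\sum_{l=1}^k|\langle\kappa_we_l,h\rangle|^2
\end{equation}
for every $h\in H^2$ that is rational of bounded order and has its poles in $\{-\bar\alpha:\alpha\in Z\}$.
\end{lemma}

\begin{proof}
Choose a maximal family of points $w_j\in Z$ such that the discs $B(w_j,1/20)$ are disjoint, and put $B_j=B(w_j,3/4)$. By maximality, for each $\alpha\in Z$ the closure of $B(\alpha,1/2)$ lies in some $B_j$.

For each $j$, either $B(w_j,1/20)$ contains a whole connected component of $Z$, or it contains a part of $Z$ of length at least $\Re w_j/20$. By (S2) the first case occurs for a bounded number of $j$. By (S3) it follows that $\sum\Re w_j\le Ct$, if the sum runs over the $w_j$ in a square of side $t$ that rests on $i\R$. The same is then true if each $w_j$ is moved to a point of $\overline{B_j}$ at which $|f|$ is maximal. Carleson's embedding theorem \cite[Chapter~II]{Gar} yields
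\begin{equation}\label{eq:carl}
\sum_j\Re w_j\,\sup_{B_j}|f|^2\le C\|f\|^2 .
\end{equation}

Write $h(\zeta)=p(\zeta)/\prod_{i=1}^\nu(\zeta+\bar\alpha_i)$ with $\alpha_i\in Z$ and $\deg p<\nu\le C$. On $i\R$ the function $\bar h$ coincides with
\[
h^\#(\zeta)=\overline{p(-\bar\zeta)}\Big/\prod_{i=1}^\nu(\alpha_i-\zeta).
\]
Let $\Omega=\bigcup_iB(\alpha_i,1/2)$. The residue theorem gives
\begin{equation}\label{eq:contour}
|\langle f,h\rangle|\le\frac1{2\pi}\int_{\partial\Omega}|f|\,|h^\#|\,|d\zeta| .
\end{equation}
Let $\zeta\in\partial\Omega$ lie on $\partial B(\alpha_i,1/2)\subset B_j$, and let $w\in B_j$. For every $l$ we have $|\zeta-\alpha_l|\ge\Re\alpha_l/2$, hence $\Re\zeta\le3|\zeta-\alpha_l|$. Since $|w-\zeta|\le6\Re\zeta$, we find
\[
|w+\bar\alpha_l|\le|w-\zeta|+|\zeta-\alpha_l|+2\Re\alpha_l\le23\,|\zeta-\alpha_l| .
\]
Moreover $|-\bar\zeta-w_j|\le5\Re w_j$. As all norms on polynomials of degree less than $\nu$ are equivalent, $|p(-\bar\zeta)|^2\le C\avg_{B_j}|p|^2$. Altogether $|h^\#(\zeta)|^2\le C\avg_{B_j}|h|^2$. The contour in \eqref{eq:contour} lies on at most $\nu$ circles, so
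\[
|\langle f,h\rangle|^2\le C\sum_j(\Re w_j)^2\,\sup_{B_j}|f|^2\,\avg_{B_j}|h|^2 .
\]
Since $2\Re w\,|h(w)|^2=\sum_l|\langle\kappa_we_l,h\rangle|^2$, this proves \eqref{eq:rkt} with $c_j=C\Re w_j\sup_{B_j}|f|^2$. The bound on $\sum_jc_j$ is \eqref{eq:carl}.
\end{proof}

\begin{theo}\label{thm:main}
Let $T$ be rational of order $\le n$ and satisfy \eqref{eq:kreissT}. Then
\[
\sup_{j\ge0}\|T^j\|\le C,
\]
where $C$ depends only on $n$ and $K$.
\end{theo}

\begin{proof}
By \eqref{eq:split}, the operator $E(z)=(z-T)^{-1}-(z-\Phi)^{-1}$ from $H^2$ to $L^2$ equals $(z-\Phi)^{-1}G(z-T)^{-1}$. So the range of $E(z)^*$ is contained in the span of the functions $(\bar z-T^*)^{-1}a_i$. By Lemma~\ref{lem:basic}(3), applied to $T^*$, this span consists of rational functions of bounded order.

Fix $\gamma$. Let $Z$ be the set of all $\alpha$ such that $-\bar\alpha$ is a pole of some $(\bar z-T^*)^{-1}a_i$ with $|z|=1+\gamma$. This set is semialgebraic of bounded complexity. It has dimension at most $1$, because each point of the circle contributes finitely many $\alpha$. We apply \eqref{eq:rkt} to $h=E(z)^*g$ and take the supremum over unit vectors $g$:
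\[
\|E(z)f\|^2\le\sum_jc_j\avg_{w\in B_j}\sum_{l=1}^k\|E(z)\kappa_we_l\|^2,\qquad|z|=1+\gamma .
\]
The unit vectors $\kappa_we_l$ are rational of order $1$. By Proposition~\ref{prop:rat} and \eqref{eq:free} we have $\gamma\int\|E(z)\kappa_we_l\|^2\,d\theta\le C$ for all $w$ and $l$. Hence $\gamma\int\|E(z)f\|^2\,d\theta\le C\|f\|^2$. Using \eqref{eq:free} once more, we obtain \eqref{eq:goal} for all $f\in H^2$.

The conclusion is a standard duality argument, compare \cite{Gom,SF}. With $\gamma=1/(j+1)$, Parseval's identity turns \eqref{eq:goal} into $\sum_{l=0}^j\|T^lf\|^2\le C(j+1)\|f\|^2$. The same holds for $T^*$. Thus
\[
(j+1)\,|\langle T^jf,g\rangle|\le\sum_{l=0}^j\|T^lf\|\,\|T^{*(j-l)}g\|\le C(j+1)\|f\|\,\|g\| .\qedhere
\]
\end{proof}

\section{Well-posedness and parametrization of the vertex conditions}\label{sec:wp}

\subsection{The half-space}

\begin{theo}\label{thm:half}
Under Assumptions~\ref{ass:half}, $\cA$ generates a strongly continuous semigroup if and only if there are $K$ and $\omega$ such that the half-plane $\{\Re\lambda>\omega\}$ lies in the resolvent set and \eqref{eq:kreiss} holds. In this case
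\[
\|e^{t\cA}\|\le Ce^{\omega t},\qquad t\ge0,
\]
where $C$ depends only on $k$, $m$ and $K$.
\end{theo}

\begin{proof}
Necessity is part of the Hille--Yosida theorem. For the converse we may assume $\omega=0$. Fix a real $\lambda>0$, and let $R=(\lambda-\cA)^{-1}$ and $V=2\lambda R-I$. For $|z|>1$ and $\mu=\lambda(z-1)/(z+1)$ we have $\Re\mu=\lambda(|z|^2-1)/|z+1|^2$ and
\[
(z-V)^{-1}=\frac1{z+1}+\frac{2\lambda}{(z+1)^2}(\mu-\cA)^{-1}.
\]
So $V$ satisfies \eqref{eq:kreissT} with constant $K+1$.

The operator $R$ commutes with translations in $y$. After a Fourier transform in $y$ it is therefore the direct integral of operators $R_\eta$ on $L^2(0,\infty)^k$, $\eta\in\R^{d-1}$. For almost every $\eta$, the operator $V_\eta=2\lambda R_\eta-I$ satisfies \eqref{eq:kreissT} with constant $K+1$. This holds first for a countable dense set of $z$, and then for all $z$ by the Neumann series. We show that $V_\eta$ is rational of order $\le k^2m$.

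Every test function on $\R^d$ can be translated into $\R^d_+$. Hence $\lambda\|\phi\|\le K\|(\lambda-P)\phi\|$ for all $\phi\in C_c^\infty(\R^d)^k$. It follows that $\Psi(\zeta)=(\lambda-P(\zeta,i\eta))^{-1}$ exists and is bounded on $i\R$. It is rational of order $\le km$.

Let $P_\eta=P(\partial_x,i\eta)$, with formal adjoint $P_\eta^\dagger$. By Assumption~\ref{ass:half}(1), $R(\lambda-P)\phi=\phi$ and $R^*(\lambda-P^\dagger)\phi=\phi$ for all test functions $\phi$ on $\R^d_+$. Using a countable dense family of products of test functions, we see that for almost every $\eta$
\[
R_\eta(\lambda-P_\eta)\phi=\phi,\qquad R_\eta^*(\lambda-P_\eta^\dagger)\phi=\phi\qquad\text{for all }\phi\in C_c^\infty(0,\infty)^k .
\]
The Wiener--Hopf operator $\Pi_+\Psi$ satisfies the same two identities. So the range of $F=R_\eta-\Pi_+\Psi$ consists of $L^2$-solutions of $(\lambda-P_\eta)u=0$, and the range of $F^*$ of $L^2$-solutions of $(\lambda-P_\eta^\dagger)u=0$.

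Each component of a solution of $(\lambda-P_\eta)u=0$ is annihilated by the nonzero scalar operator $\det(\lambda-P_\eta)$, whose order is at most $km$. The $L^2$-solutions thus form a space of dimension at most $k^2m$, and their Laplace transforms are rational of order $\le km$. The same applies to $P_\eta^\dagger$. Hence $V_\eta$ is rational of order $\le k^2m$.

By Theorem~\ref{thm:main}, $\|V^j\|\le C$ for all $j$, with $C$ independent of $\lambda$. The powers of $\lambda R=(I+V)/2$ are convex combinations of powers of $V$. Therefore $\|(\lambda R)^j\|\le C$ for all $j\ge0$ and $\lambda>0$, and the Hille--Yosida theorem completes the proof.
\end{proof}

\subsection{Networks}

We return to \eqref{eq:net}, on a finite network with edges of finite length. The unknown $u_\me$ takes values in $\C^{k_\me}$.

\begin{assums}\label{ass:net}
For each edge $\me$ the following holds.
\begin{enumerate}[(1)]
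\item The matrices $M_\me$ and $M_{\me,j}$ are constant, and $M_\me$ is invertible.
\item There is a positive definite matrix $Q_\me$ such that $Q_\me M_\me$ and all $Q_\me M_{\me,j}$ are Hermitian.
\item $N_\me$ is a bounded measurable matrix function of $(x,y)$.
\end{enumerate}
\end{assums}

Replacing $u_\me$ by $Q_\me^{1/2}u_\me$, we may and do assume that $M_\me$ and $M_{\me,j}$ are Hermitian. Let $\gamma_\mv(u)\in\C^{k_\mv}$ collect the values of $u$ at all endpoints of edges that lie at $\mv$. Given subspaces $Y_\mv\subset\C^{k_\mv}$, let $\cA$ be the right-hand side of \eqref{eq:net} on the domain
\[
D(\cA)=\{u\in L^2:\ \cA u\in L^2,\ \gamma_\mv(u)\in Y_\mv\text{ for all }\mv\}.
\]
The traces exist in $H^{-1}(\R^{d-1})$, since $M_\me$ is invertible.

Fix a vertex $\mv$. Orient all edges at $\mv$ away from it, which may change the sign of $M_\me$, and prolong them to half-lines. A loop gives two half-lines. On this star, after a Fourier transform in $y$, the principal part of \eqref{eq:net} reads
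\begin{equation}\label{eq:star}
\mathcal L_\eta u=M_\mv u'+iL_\mv(\eta)u,\qquad M_\mv=\diag(\pm M_\me),\quad L_\mv(\eta)=\diag\Big(\sum_j\eta_jM_{\me,j}\Big).
\end{equation}
Let $A_{\mv,\eta}$ be the operator $\mathcal L_\eta$ on $\{u\in H^1(0,\infty)^{k_\mv}:u(0)\in Y_\mv\}$.

For $\xi\in\C^{k_\mv}$, let $\xi_\inn$ and $\xi_\out$ be the components of $|M_\mv|^{1/2}\xi$ in the negative and in the positive spectral subspace of $M_\mv$. They are the amplitudes of the waves that enter and leave the edges. For a function $u$ we write $u_\inn$ and $u_\out$ for those of $u(0)$. Integration by parts gives
\begin{equation}\label{eq:green}
\langle\mathcal L_\eta u,v\rangle+\langle u,\mathcal L_\eta v\rangle=u_\inn\cdot\bar v_\inn-u_\out\cdot\bar v_\out .
\end{equation}

Let $\Re\lambda>0$. The matrix $M_\mv^{-1}(\lambda-iL_\mv(\eta))$ has no imaginary eigenvalues. Deforming $\eta$ to $0$, we see that the dimension of the space of decaying solutions of $\lambda u=\mathcal L_\eta u$ is the number of negative eigenvalues of $M_\mv$. By \eqref{eq:green}, these solutions satisfy
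\begin{equation}\label{eq:flux}
2\Re\lambda\,\|u\|^2=|u_\inn|^2-|u_\out|^2 .
\end{equation}
Hence they are parametrized by $u_\inn$, and
\[
u_\out=S_\mv(\lambda,\eta)\,u_\inn,\qquad\|S_\mv(\lambda,\eta)\|<1 .
\]
The \emph{reflection matrix} $S_\mv$ is block diagonal with respect to the edges, and it does not depend on $Y_\mv$.

\begin{lemma}\label{lem:res}
Let $Y_\mv=\{\xi:\xi_\inn=B_\mv\xi_\out\}$ for some matrix $B_\mv$. Let $\Re\lambda>0$ and $S=S_\mv(\lambda,\eta)$. Then $\lambda$ lies in the resolvent set of $A_{\mv,\eta}$ if and only if $I-B_\mv S$ is invertible. In this case $\Re\lambda\,\|(\lambda-A_{\mv,\eta})^{-1}\|$ differs by at most $1$ from $\chi_\mv(\lambda,\eta)/2$, where
\begin{equation}\label{eq:chi}
\chi_\mv(\lambda,\eta)=\big\|(I-S^*S)^{1/2}\,(I-B_\mv S)^{-1}B_\mv\,(I-SS^*)^{1/2}\big\| .
\end{equation}
\end{lemma}

\begin{proof}
With the boundary condition $u_\inn=0$, the operator $\mathcal L_\eta$ is a bounded skew-adjoint perturbation of the generator of a family of shifts. Its resolvent $R_\flat$ at $\lambda$ thus satisfies $\|R_\flat\|\le1/\Re\lambda$. Let $\mathcal Of=(R_\flat f)_\out$, and let $\mathcal Pa$ be the decaying solution with $u_\inn=a$. The $H^1$-solutions of $(\lambda-\mathcal L_\eta)u=f$ are the functions $R_\flat f+\mathcal Pa$, and the vertex condition reads $a=B_\mv(\mathcal Of+Sa)$. This proves the first claim, together with the formula
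\[
(\lambda-A_{\mv,\eta})^{-1}=R_\flat+\mathcal P\,(I-B_\mv S)^{-1}B_\mv\,\mathcal O .
\]

By \eqref{eq:flux}, $2\Re\lambda\,\mathcal P^*\mathcal P=I-S^*S$. Let $v$ be the decaying solution of $\bar\lambda v=-\mathcal L_\eta v$ with $v_\out=c$. Taking $u=R_\flat f$ in \eqref{eq:green} shows that $v=\mathcal O^*c$. Taking $u=\mathcal Pa$ shows that $v_\inn=S^*c$. Taking $u=v$ then gives $2\Re\lambda\,\mathcal O\mathcal O^*=I-SS^*$. So the last term in the resolvent formula has norm $\chi_\mv/(2\Re\lambda)$.
\end{proof}

We can now describe all well-posed vertex conditions.

\begin{theo}\label{thm:net}
Under Assumptions~\ref{ass:net}, $\cA$ generates a strongly continuous semigroup on $L^2$ if and only if the following conditions hold at every vertex $\mv$.
\begin{enumerate}[(i)]
\item $Y_\mv=\{\xi:\xi_\inn=B_\mv\xi_\out\}$ for some matrix $B_\mv$.
\item $I-B_\mv S_\mv(\lambda,\eta)$ is invertible for all $\Re\lambda>0$ and $\eta\in\R^{d-1}$, and
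\[
\sup_{\Re\lambda>0,\ \eta\in\R^{d-1}}\chi_\mv(\lambda,\eta)<\infty .
\]
\end{enumerate}
\end{theo}

\begin{proof}
The term $N_\me u_\me$ is a bounded perturbation, so we assume $N_\me=0$. Then $\cA$ is the direct integral of operators $A_\eta$ on the one-dimensional network, and $A_\eta-A_0$ is bounded and linear in $\eta$. If one $A_\eta$ is a generator, then all of them are, and $e^{tA_\eta}$ is norm continuous in $\eta$. Fix $t_0>0$. Applying the Hille--Yosida theorem to the fibres, we see that $\cA$ is a generator if and only if $A_0$ is one and
\begin{equation}\label{eq:fibres}
\sup_\eta\ \sup_{0\le t\le t_0}\|e^{tA_\eta}\|<\infty .
\end{equation}

\emph{Step 1: $A_0$ is a generator if and only if (i) holds.} This is known \cite{Eng,JMZ}. Sufficiency follows by the method of characteristics, which applies to $A_{\mv,0}$ as well. We recall why (i) is necessary. Suppose that $0\ne\xi\in Y_\mv$ and $\xi_\out=0$. Cutting off $e^{\lambda xM_\mv^{-1}}\xi$ away from $\mv$, we get functions $u\in D(A_0)$ for which $\|(\lambda-A_0)u\|/\|u\|$ is exponentially small as $\lambda\to+\infty$. This is impossible for a generator. So $\xi\mapsto\xi_\out$ is injective on $Y_\mv$. The adjoint $A_0^*$ has the vertex spaces $(M_\mv Y_\mv)^\perp$, with the roles of $\inn$ and $\out$ exchanged. The same argument gives $k_\mv-\dim Y_\mv\le\dim\{\xi_\inn\}$. Hence $\xi\mapsto\xi_\out$ is bijective on $Y_\mv$, which is (i).

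\emph{Step 2: reduction to stars.} Assume (i). Let $\ell=\min\ell_\me$, $c=\max\|M_\me\|$ and $t_0=\ell/(8c)$. By the local energy estimate, supports spread inside the edges at speed at most $c$, whatever $\eta$ is. Split an initial datum into its parts within distance $\ell/3$ of each vertex and a remainder. Up to time $t_0$, the part near $\mv$ stays within distance $\ell/2$ of $\mv$, so it evolves in the same way on the network and on the star at $\mv$. The remainder reaches no vertex and keeps its norm. The same splitting applies to data on a star. Therefore \eqref{eq:fibres} holds if and only if the corresponding bound holds for $A_{\mv,\eta}$ at every $\mv$.

\emph{Step 3: the stars.} By a dilation, $A_{\mv,s\eta}$ is unitarily equivalent to $sA_{\mv,\eta}$ for $s>0$. The bound from Step~2 is therefore equivalent to
\[
\sup_\eta\ \sup_{t\ge0}\|e^{tA_{\mv,\eta}}\|<\infty .
\]
By Theorem~\ref{thm:half} with $d=1$ and $\omega=0$, whose constant does not depend on $\eta$, this holds if and only if $\Re\lambda\,\|(\lambda-A_{\mv,\eta})^{-1}\|$ is bounded for $\Re\lambda>0$ and $\eta\in\R^{d-1}$. By Lemma~\ref{lem:res} this is (ii).
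\end{proof}

\begin{rems}
(1) The maximal dissipative conditions of \cite{LP} are those with $\|B_\mv\|\le1$. For them $\chi_\mv\le4$, by Lemma~\ref{lem:res}. The uniform Kreiss--Lopatinskii condition says that $(I-B_\mv S_\mv)^{-1}$ is bounded, which also implies (ii). For $d=1$ we have $S_\mv=0$, and (ii) is void.

(2) Criteria for the resolvent estimate in terms of reflection coefficients go back to \cite{AS,Sak}. The new point is that (ii) yields a semigroup.

(3) Condition (ii) is a first-order statement about matrices. By the Tarski--Seidenberg theorem, the well-posed matrices $B_\mv$ form a semialgebraic set, and well-posedness is decidable for algebraic data.

(4) Our proof uses constant principal coefficients and flat boundaries, and it gives no explicit value for $C$. We do not know whether every generator in Theorem~\ref{thm:half} is quasi-dissipative for some equivalent, possibly nonlocal, inner product.
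\end{rems}

\section{Examples}\label{sec:ex}

\subsection{Dirac layers with equal speeds}

Let $d=2$. Suppose that the edges $1,\dots,J$ start at $\mv$ and carry the massless Dirac equation
\[
\dot u_j=c_j\begin{pmatrix}1&0\\0&-1\end{pmatrix}\partial_xu_j+c_j\begin{pmatrix}0&-i\\i&0\end{pmatrix}\partial_yu_j,\qquad c_j>0 .
\]
A direct computation gives $S_\mv=\diag(s_1,\dots,s_J)$. Here $s_j=0$ for $\eta=0$, and otherwise $s_j$ is the solution in the unit disc of
\begin{equation}\label{eq:s}
\frac1{s_j}-s_j=\frac{2\lambda}{c_j\eta}.
\end{equation}
As $\lambda$ runs through $\C_+$, $s_j$ fills the right half of the disc if $\eta>0$, and the left half if $\eta<0$.

If all $c_j$ are equal, then $S_\mv=sI$, where $s$ ranges over a dense subset of the disc. Condition (ii) then says that $(1-|s|^2)\|(I-sB_\mv)^{-1}B_\mv\|$ is bounded for $|s|<1$. By the Kreiss matrix theorem, the junction is well-posed if and only if the matrix $B_\mv$ is power bounded.

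\subsection{Coupled surface waves}

Now let $J=2$, $c_1<c_2$, and
\[
B_\mv=\begin{pmatrix}e^{i\vartheta_1}&b\\0&e^{i\vartheta_2}\end{pmatrix},\qquad b\ne0,\quad|\vartheta_j|<\frac\pi2 .
\]
Put $v_j=c_j\sin\vartheta_j$. We claim that the junction is well-posed if and only if
\begin{equation}\label{eq:surface}
v_1\ne v_2\quad\text{and}\quad|v_2|<c_1 .
\end{equation}

The matrix in \eqref{eq:chi} is triangular, and its diagonal entries have modulus at most $2$. Its off-diagonal entry has modulus $|b|\,g_1g_2$, where
\[
g_j=\frac{(1-|s_j|^2)^{1/2}}{|e^{-i\vartheta_j}-s_j|}.
\]
For $\eta\le0$ the $g_j$ are bounded, so by homogeneity we may take $\eta=1$. By \eqref{eq:s}, $g_j$ is bounded outside each neighbourhood of $\lambda=iv_j$, and near this point $g_j\asymp(\Re\lambda)^{1/2}/|\lambda-iv_j|$. Taking real parts in \eqref{eq:s}, we find that $1-|s_j|^2\asymp\Re\lambda$ near $i\tau$ if $|\tau|<c_j$. If $|\tau|\ge c_j$, then $(1-|s_j|^2)/\Re\lambda\to\infty$ as $\lambda\to i\tau$. Since $|v_1|<c_1<c_2$, the product $g_1g_2$ is bounded exactly when \eqref{eq:surface} holds.

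In physical terms, each layer carries a surface wave of velocity $v_j$. The two velocities must differ, and each wave must be slower than the bulk waves of the other layer.

Neither classical theory applies to these junctions. The uniform Kreiss--Lopatinskii condition fails, because $\det(I-B_\mv S_\mv)\to0$ as $\lambda\to iv_j$. A constant symmetrizer on the star must commute with both Hermitian coefficient matrices, so it is a positive scalar on each layer. Dissipativity would thus require $\|DB_\mv D^{-1}\|\le1$ for some positive diagonal matrix $D$. This is impossible, since the first row of $DB_\mv D^{-1}$ has norm greater than $1$.

\subsection{Difference schemes}

Consider the operator $T$ on $\ell^2(\mathbb N_0\times\Z^{d-1})^k$ given by
\[
(Tu)_j=\sum_{l=-m}^mA_lu_{j+l}\quad(j\ge m),\qquad(Tu)_j=\sum_{l=0}^{2m}B_{jl}u_l\quad(0\le j<m),
\]
where $A_l$ and $B_{jl}$ are bounded convolution operators on $\ell^2(\Z^{d-1})^k$. Explicit multistep schemes take this form after enlarging $k$.

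Which spectral conditions make such a scheme stable has been discussed since \cite{Tre,KW}. Power boundedness was proved for various classes of schemes under a uniform Lopatinskii condition \cite{Wu,CG}. Coulombel and Faye \cite{CF} treated scalar dissipative schemes with simple eigenvalues on the unit circle. Theorem~\ref{thm:main} gives a criterion that needs none of these restrictions.

\begin{cor}
$T$ is power bounded if and only if it satisfies \eqref{eq:kreissT} for some $K$. The bound on the powers depends only on $k$, $m$ and $K$.
\end{cor}

\begin{proof}
Necessity follows from the Neumann series. For the converse, take the Fourier transform in $\Z^{d-1}$. Almost every fibre satisfies \eqref{eq:kreissT}, and it is a banded block Toeplitz operator plus a finite matrix. Map the $j$-th basis vector of $\ell^2(\mathbb N_0)$ to $\frac{\sqrt2}{\zeta+1}\big(\frac{\zeta-1}{\zeta+1}\big)^j$. This unitary map turns each fibre into a rational operator of order $\le k(2m+1)$, to which Theorem~\ref{thm:main} applies.
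\end{proof}

\appendix
\section{On semialgebraic functions}\label{app}

A subset of $\R^p$ is \emph{semialgebraic of complexity $\le n$} if $p\le n$ and the set is a Boolean combination of sign conditions on at most $n$ real polynomials of degree at most $n$. A function has this property if its graph does, and $\C$ is identified with $\R^2$. The size of the coefficients plays no role. We use the following classical facts, see \cite{BCR} and, for (S3), \cite{YC}.
\begin{enumerate}[(S1)]
\item (Tarski--Seidenberg) A set defined by a first-order formula from sets of complexity $\le n$ is semialgebraic. Its complexity is bounded in terms of $n$ and the length of the formula.
\item A set of complexity $\le n$ has at most $C(n)$ connected components. For a real function of one variable of complexity $\le n$, the domain splits into at most $C(n)$ intervals of monotonicity, and the graph lies in the zero set of a nonzero polynomial of degree at most $C(n)$.
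\item (Cauchy--Crofton) A planar set of complexity $\le n$ and dimension at most $1$ has length at most $C(n)\,t$ in every disc of radius $t$.
\item An unbounded nondecreasing semialgebraic function on $[1,\infty)$ eventually exceeds $L\mapsto L^\alpha$ for some $\alpha>0$.
\end{enumerate}

\begin{lemma}\label{lem:nolog}
Let $x$ be a $C^1$ curve in a Hilbert space, defined on $(0,\infty)$, such that $(r,s)\mapsto\|x(r)-x(s)\|$ is semialgebraic of complexity $\le n$. Then
\[
\|x(a)-x(b)\|\le C(n)\sup_{a\le r\le b}r\|x'(r)\|\qquad\text{for all }0<a\le b .
\]
\end{lemma}

\begin{proof}
For $L\ge1$ let $\psi(L)$ be the supremum of $D(a,b)$ over all pseudometrics $D$ on $(0,\infty)$ of complexity $\le n$ and all $0<a\le b\le La$ such that
\begin{equation}\label{eq:D}
D(r,s)\le\frac{s-r}r\qquad\text{for }a\le r\le s\le b .
\end{equation}
The sets of complexity $\le n$ form finitely many semialgebraic families, with the coefficients of the polynomials as parameters. Hence $\psi$ is semialgebraic by (S1). It is nondecreasing, and subdividing $[a,b]$ shows that $\psi(L)\le\log L$. By (S4), $\psi$ is bounded by a constant $C(n)$.

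If $r\|x'(r)\|\le\delta$ on $[a,b]$ for some $\delta>0$, then $D(r,s)=\|x(r)-x(s)\|/\delta$ has complexity $\le n$ and satisfies \eqref{eq:D}. So $D(a,b)\le C(n)$.
\end{proof}

The last lemma is a doubling inequality for algebraic functions, of the kind studied in \cite{RY}. We deduce it from Cartwright's theorem \cite[Theorem~2.3]{Hay}: if $g(z)=\sum_jg_jz^j$ is holomorphic in the unit disc and takes no value more than $p$ times, then $|g(z)|\le C(p)\,(1-|z|)^{-2p}\max_{j\le p}|g_j|$.

\begin{lemma}\label{lem:doubling}
Let $\beta_1,\dots,\beta_n$ be holomorphic in $\{|z|>1\}$ and semialgebraic of complexity $\le n$. There is a set $\Sigma_0\subset\C$ of at most $C(n)$ points with the following property. If $\Delta(z_0,t)\cap\Sigma_0=\emptyset$ and $\Delta(z_0,t/50)\subset\{|z|>1\}$, then every linear combination $g$ of the $\beta_i$ satisfies
\[
|g(z)|^2\le C(n)\avg_{\Delta(z_0,t/50)}|g|^2\qquad\text{whenever }|z|>1\text{ and }|z-z_0|\le t/2 .
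\]
\end{lemma}

\begin{proof}
By (S2), the real and imaginary parts of $\beta_i$ are algebraic of degree at most $C(n)$ on the ray $(1,\infty)$. Taking resultants and using the identity theorem, we find an irreducible polynomial $p_i$ of degree at most $C(n)$ with $p_i(z,\beta_i(z))=0$ for all $|z|>1$. Let $\Sigma_0$ consist of the zeros of the leading coefficients and of the discriminants of the $p_i(z,\cdot)$.

By the monodromy theorem, each $\beta_i$ extends holomorphically from $\Delta(z_0,t/50)$ to $\Delta(z_0,t)$. The extension agrees with $\beta_i$ on the connected set $\Delta(z_0,t)\cap\{|z|>1\}$. Again by resultants, the extension of $g$ satisfies an irreducible polynomial equation of degree at most $C(n)$. So it is either constant or takes no value more than $C(n)$ times. Cartwright's theorem bounds $g$ on the disc $|z-z_0|\le t/2$ by its first $C(n)$ normalized Taylor coefficients at $z_0$. These are in turn bounded by $C(n)$ times the quadratic mean of $g$ over $\Delta(z_0,t/50)$.
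\end{proof}

\end{document}
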